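# Extended States for Planar Quasicrystals: the Bethe–Sommerfeld Conjecture at Every Diophantine Frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $H=-\Delta+V$ in dimension two, where $V$ is a quasi-periodic trigonometric polynomial with any number of basic frequencies. We assume an explicit Diophantine condition, and that parallel frequencies of $V$ are commensurate. We prove that the absolutely continuous spectrum contains a semiaxis, and that at each of its energies there are eigenfunctions close to plane waves in most directions. No frequencies are discarded during the proof, so the result covers the standard quasicrystal potentials with rotational symmetry of any order. Resonances are counted by the Pila–Wilkie method, which applies because the isoenergetic curves contain no algebraic arcs.

## 1. Introduction

This paper concerns the operator $H=-\Delta+V(\mathbf x)$ in $L^2(\mathbb R^2)$ with a real potential
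$$
V(\mathbf x)=\sum_{n\in\mathbb Z^b,\ 0<|n|\le Q}V_n\,e^{i\langle\omega n,\mathbf x\rangle},\qquad \omega n=n_1\omega_1+\dots+n_b\omega_b .
$$
The vectors $\omega_j\in\mathbb R^2$ span the plane and are rationally independent, and $b$ is arbitrary. We call $\omega n$ a *frequency of $V$* if $V_n\ne0$. Two conditions are imposed.

**(D)** There are $c,\tau>0$ such that, for all $n,m\in\mathbb Z^b$, the area $|\omega n\wedge\omega m|$ is either zero or at least $c(|n|+|m|)^{-\tau}$.

**(P)** Parallel frequencies of $V$ are commensurate.

In dimension one a Diophantine condition suffices for absolutely continuous spectrum at high energies [DS, E], but the spectrum typically has infinitely many gaps. In higher dimensions the gaps are expected to disappear. For periodic potentials this is the Bethe–Sommerfeld conjecture, now a theorem (see [Pa]).

Karpeshina and Shterenberg proved its quasi-periodic version for the frequency module $\mathbb Z^2+\alpha\mathbb Z^2$. They treated $(-\Delta)^l+V$, $l\ge2$, in [KS1, KS2], and the case $l=1$ in [KS3], under conditions which amount to (D) and (P) for that module. Karpeshina, Parnovski and Shterenberg [KPS] then allowed any dimension and any $b$, for a set of frequencies of full measure. This set depends on $V$ and is produced by the proof. It contains no quasicrystal, since a module with a non-crystallographic rotational symmetry violates their strong Diophantine condition. They remark that the method of [KS3] probably extends to other planar modules with $b=4$, but could not be extended to larger $b$.

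**Theorem 1.1.** *Assume (D) and (P). There is $\lambda_*$ for which the following statements hold.*

1. *The spectrum of $H$ contains $[\lambda_*,\infty)$.*

2. *There is a closed set $\mathcal G\subset\mathbb R^2$, filling a fraction $1-O(R^{-1/3})$ of the disc $|k|\le R$, such that for every $k\in\mathcal G$ the equation $H\Psi=E(k)\Psi$ has a solution*
$$
\Psi(k,\mathbf x)=e^{i\langle k,\mathbf x\rangle}\Big(1+\sum_{n\ne0}u_k(n)e^{i\langle\omega n,\mathbf x\rangle}\Big),\qquad \sum_{n\neq0}|u_k(n)|=O(|k|^{-1/3}),
$$
*with $E(k)=|k|^2+O(|k|^{-1/3})$.*

3. *For every $\lambda\ge\lambda_*$ the isoenergetic set $\{k\in\mathcal G:E(k)=\lambda\}$ has the form $\{\varkappa(\lambda,\nu)\nu:\nu\in\mathcal B(\lambda)\}$. Here $\mathcal B(\lambda)$ is a subset of the unit circle of length $2\pi-O(\lambda^{-1/6})$, and $\varkappa=\lambda^{1/2}+O(\lambda^{-2/3})$.*

4. *The corresponding branch of the spectrum is absolutely continuous, and its spectral type on $[\lambda_*,\infty)$ is Lebesgue measure.*

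By Liouville's inequality, (D) holds whenever the $\omega_j$ have algebraic coordinates. So the theorem applies to
$$
V(\mathbf x)=\sum_{j=0}^{q-1}a_j\cos\Big(x_1\cos\frac{\pi j}q+x_2\sin\frac{\pi j}q+\theta_j\Big)
$$
for every $q$ and all real $a_j,\theta_j$. The case $q=4$ is the eightfold optical quasicrystal, studied numerically in [Z]. Also, by the Borel–Cantelli lemma, almost every $\omega$ satisfies (D), and satisfies (P) for all $V$ at once. Thus in the plane the exceptional set of [KPS] becomes explicit and independent of $V$.

The proof is a multiscale analysis in momentum space, as in [KS1, BGS]. Such an analysis needs far fewer than $L$ resonant sites in a box of size $L$ in $\mathbb Z^b$. In [KS2, KS3] this comes from the geometry of $\mathbb Z^2+\alpha\mathbb Z^2$, and in [Bo, KPS] from the removal of frequencies. For a general module, even a parabola may carry more than $L$ of the points $\omega n$, $|n|\le L$.

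We show inductively that the resonant set contains no algebraic arcs of bounded degree. The method of Bombieri–Pila and Pila–Wilkie [BP, PW] then leaves only $L^\varepsilon$ resonant sites. With so few sites, Cartan's estimate excludes algebraic arcs at the next scale. A related condition, the absence of line segments, was used by Bourgain and Kachkovskiy [BK].

The induction cannot start from the free operator, whose isoenergetic curve is a circle. We show that every non-zero $V$ destroys algebraicity. An algebraic arc would continue to a diffraction zone, where it would make the dispersion relation of a Hill operator algebraic.

We do not prove that the high-energy spectrum is purely absolutely continuous, and the first step of the induction is two-dimensional. Condition (P) serves, as in [KS3], to make the directional operators periodic.

Sections 2 and 3 contain preliminary lemmas. Section 4 is the first step and Section 5 the induction. The eigenfunctions are constructed in Section 6, and Section 7 completes the proof. A lemma on Hill's equation is proved in the Appendix.

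## 2. Preliminary Remarks

We assume $V\not\equiv0$ and take $\lambda=\rho^2$ large. The constants $C,c$ do not depend on $\rho$ or on the scale. We use the maximum norm on $\mathbb Z^b$ and put $\Lambda_L=\{|n|\le L\}$. Taking a basis vector for $m$ in (D) gives
$$
|\omega n|\ge c|n|^{-\tau},\qquad n\neq0. \tag{2.1}
$$

For $k\in\mathbb C^2$ let $d_n(k)=\langle k+\omega n,k+\omega n\rangle-\lambda$, the product being bilinear, and
$$
(T(k)u)(n)=d_n(k)u(n)+\sum_mV_{n-m}u(m).
$$
This is the action of $H-\lambda$ on $\sum u(n)e^{i\langle k+\omega n,\mathbf x\rangle}$. Replacing $k$ by $k+\omega n$ translates the lattice. Put
$$
s_L(k)=\min\{\|T(k)u\|:\ \|u\|=1,\ \operatorname{supp}u\subset\Lambda_L\},\qquad Y_L=\{k:\ s_L(k)\le e^{-\sqrt L}\}.
$$
Thus $s_L$ is the least singular value of a rectangular matrix, which we call the matrix of the box $\Lambda_L$.

A site $n$ is *$(\ell,K)$-regular* if, for all $u$,
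$$
|u(n)|\le K\max_{|m-n|\le\ell}|Tu(m)|+\tfrac12\max_{|m-n|\le\ell}|u(m)| .
$$
It is *resonant* if $|d_n|<v_0:=2+2\sum|V_m|$. Since
$$
|u(n)|\le|d_n|^{-1}\Big(|Tu(n)|+\sum_m|V_{n-m}||u(m)|\Big), \tag{2.2}
$$
a non-resonant site is $(Q,1)$-regular. If $\Lambda_L$ has no resonant sites, then $s_L\ge1$.

**Lemma 2.1.** *Suppose all sites of $\Lambda_L$ outside a set $S$ are $(\ell,K)$-regular, where $\ell,K\ge1$.*

*(a) If $u$ is supported in $\Lambda_L$, then $\|u\|_\infty\le\max(2K\|Tu\|_\infty,\max_S|u|)$. Hence the matrix of $\Lambda_L$ has at most $|S|$ singular values below $(2K)^{-1}|\Lambda_L|^{-1/2}$.*

*(b) If $L$ is large, $(|S|+1)\ell\le L^{1/3}$, $K\le e^{\sqrt L/2}$ and $s_L\ge e^{-2\sqrt L}$, then the site $0$ is $(L,e^{3\sqrt L})$-regular.*

*Proof.* For (a), consider a site where $|u|$ is largest, and then apply the min-max principle to the vectors vanishing on $S$.

For (b), choose $r\in[L/4,3L/4]$ such that the shell $\big||n|-r\big|\le L/(5|S|+5)$ misses $S$. Iterating the regularity inequality $t\ge L^{2/3}/10$ times gives
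$$
|u(n)|\le2K\max_{\Lambda_L}|Tu|+2^{-t}\max_{\Lambda_L}|u|\qquad\text{when }\big||n|-r\big|\le Q .
$$
Only these sites enter the commutator of $T$ with $\mathbf 1_{\Lambda_r}$. It remains to use $|u(0)|\le s_L^{-1}\|T(\mathbf 1_{\Lambda_r}u)\|$. ∎

The *complexity* of a semi-algebraic set is the sum of the degrees of its defining polynomials. We use the following facts, in a fixed dimension.

- A set of complexity $B$ has at most $B^C$ components, which are path-connected. Its closure and its projections have complexity at most $B^C$. It has a cylindrical decomposition into at most $B^C$ analytic cells [BPR].
- In a family of bounded complexity, the relation "to lie in the same component" has bounded complexity, and two such points are joined by a path of bounded complexity. This follows from Hardt's theorem [BCR, §9.3].
- A subset of the unit cube of dimension $m$ and complexity $B$ is covered by $C_rB^C$ images of maps from $(0,1)^m$ whose derivatives up to order $r$ are bounded by $C_r$ [BN, Theorem 1].

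The set $Y_L$ has complexity at most $L^C$, because its complement is described by the positivity of principal minors. From now on, a *curve* is the zero set in $\mathbb C^2$ of a non-zero polynomial of degree at most $D$.

**Proposition 2.2.** *There are $D\geq1$ and $0<\beta<1/10$ with the following property. For every $\kappa_0>0$, all large $\rho$ and all $L\ge\rho^{\kappa_0}$, we have in the strip $|\operatorname{Im}k|\le1/\log L$:*

*(A$_L$) every path in $Y_L$ that lies on a curve has diameter at most $e^{-L^\beta}$;*

*(B$_L$) if $s_L(k)\ge e^{-2\sqrt L}$, then the site $0$ is $(L,e^{3\sqrt L})$-regular.*

This is proved in Sections 4 and 5.

## 3. Lattice Points and Cartan's Estimate

The first lemma follows the scheme of [PW], adapted to thin sets of growing complexity.

**Lemma 3.1.** *For every $\varepsilon>0$ there are $D$ and $C$ such that the following holds for $L\ge C$. Let $X\subset\mathbb R^2$ have complexity $B$. Suppose that every path in $X$ lying on a real algebraic curve of degree at most $D$ has diameter at most $\eta=L^{-C}$. Then $\omega n\in X$ for at most $CB^CL^\varepsilon$ sites $n\in\Lambda_L$.*

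*Proof.* Call these sites marked. We show by induction on $m$ that an irreducible variety $Z\subset\mathbb C^b$ of dimension $m$ and degree at most $d$ contains at most $CB^CL^{m^2\varepsilon}$ marked sites. Here $C$ and $D$ depend on $m,d,\varepsilon$. The case $Z=\mathbb C^b$ then gives the lemma, and the case $m=0$ is trivial.

Let $Z_{\mathbb R}=Z\cap\mathbb R^b$ and $\delta=L^{-C_0}$, with $C_0$ chosen below. For $z\in Z_{\mathbb R}$, let $Z_z$ be the component of $z$ in the intersection of $Z_{\mathbb R}$ with the closed $\delta$-ball about $z$. We distinguish two kinds of marked sites.

*Sites with $\omega Z_n\subset X$.* Each point of $Z_n$ is joined to $n$ by a path of bounded complexity, whose image lies on a plane curve of bounded degree. So, if $D$ is large, $n$ belongs to
$$
W=\{z\in Z_{\mathbb R}\cap[-L,L]^b:\ |\omega z'-\omega z|\le\eta\ \text{ for all }z'\in Z_z\}.
$$
This set has bounded complexity, hence boundedly many components. Two points $n,n'$ of one component are joined in $W$ by a path of length at most $CL$. Cutting it into pieces of length $\delta$ gives $|\omega(n-n')|\le C\eta L/\delta$. By (2.1), $n=n'$ if the exponent in $\eta$ is large enough. So there are boundedly many sites of this kind.

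*The remaining sites.* They lie within $\delta$ of the boundary $F$ of $Z_{\mathbb R}\cap\omega^{-1}X$ relative to $Z_{\mathbb R}$. The set $F$ has dimension less than $m$ and complexity at most $B^C$. If $m=1$, it is finite and we are done.

Let $m\ge2$. Choose $m$ coordinates that are algebraically independent on $Z$, and let $f_1,\dots,f_M$ be the monomials of degree at most $e$ in them. Then $M\ge e^m/m!$. Cover $L^{-1}F\cap[-2,2]^b$ by $CB^C$ charts of class $C^r$, with $r=r(M)$ large. Cut their domains into cubes of side $L^{-\varepsilon}$.

If the sites $n_1,\dots,n_M$ lie within $\delta$ of one of the resulting pieces of $F$, then
$$
|\det f_i(n_j)|\le CL^{eM}\big(L^{-c\varepsilon M^{m/(m-1)}}+\delta\big),\qquad c=c(m).
$$
This is the Bombieri–Pila estimate. It follows from Taylor's formula, because there are only $O(j^{m-1})$ monomials of degree at most $j$ in $m-1$ variables. Choose $e$ large and then $C_0>eM$. The determinant is an integer of modulus less than $1$, so it vanishes.

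Hence the sites near one piece lie on a hypersurface of degree at most $e$ that does not contain $Z$. By Bézout's theorem it cuts $Z$ in boundedly many varieties of dimension $m-1$ and bounded degree. There are at most $CB^CL^{(m-1)\varepsilon}$ pieces, and the induction hypothesis applies. ∎

The second lemma is a version, along curves, of the matrix Cartan estimate of [BGS].

**Lemma 3.2.** *Let $A(k)$ be a holomorphic matrix with $m$ columns and at least $m$ rows on the unit ball of $\mathbb C^2$. Let $s(k)$ be its least singular value, and let $\gamma$ be a curve. Assume, with $\delta_0,\delta_1\le1/2$, $\delta_2<\delta_0$ and a small constant $c_D$, that:*

- *$\|A(k)-A(0)\|\le\delta_0/2m$, and $A(0)$ has at most $M$ singular values below $\delta_0$;*
- *$\gamma\cap\{s<\delta_1\}$ is covered by balls whose radii sum to at most $c_D$.*

*If a path in $\gamma\cap\{s\le\delta_2\}$ joins $0$ to the sphere of radius $\eta\le c_D$, then*
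$$
\log(1/\delta_2)\le C_DM\log(1/\delta_1)\log(1/\eta).
$$

*Proof.* The function $\frac12\log\det A^*A=\log\|\wedge^mA\|$ is plurisubharmonic. Subtract from it the logarithms of those singular values of $A(0)$ that are at least $\delta_0$, and call the result $\phi$. The first assumption gives
$$
M\log s-C\le\phi\le\log s+C,\qquad s<1 .
$$

Let $\gamma=\{P=0\}$, with the largest coefficient of $P$ of modulus $1$. We may stop the path when it first reaches the sphere. Choose unitary coordinates $(x,y)$ in which its endpoint has $|x|\ge\eta/2$ and $\max_{|y|\le1}|P(0,y)|\ge c$. This is possible because the first requirement allows an open cone of $y$-axes of fixed aperture. Then there are $r\in[1/4,1/2]$ and $c_1=c_1(D)$ such that $P\ne0$ for $|x|\le c_1$, $|y|=r$.

The sum $\psi(x)=\sum\phi(x,y_i)$ over the roots $|y_i|<r$ of $P(x,\cdot)$ is subharmonic for $|x|<c_1$, and $\psi\le C$. By the second assumption, $\psi\ge-CM\log(1/\delta_1)$ at some point of the disc $|x|\le c_1/10$. Cartan's estimate [L, Lecture 11] therefore gives
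$$
\psi\ge-CM\log(1/\delta_1)\log(1/\eta)
$$
on that disc, outside discs of total radius $\eta/10$. These discs cannot cover the projection of the path, on which $\psi\le\log\delta_2+C$. ∎

## 4. Step I

In this section $D$ and $\beta<1/10$ are arbitrary. We put
$$
N=\rho^\kappa,\qquad h=N^{-\sigma}.
$$
The large constant $\sigma$ is fixed in §4.3. After that, $\kappa$ is any number so small that the powers of $N$ and $1/h$ which we compare with $\rho$ are less than $\rho^{1/10}$. We prove (A$_L$) and (B$_L$) for $N^{\beta^3}\le L\le N$.

### 4.1. Directional operators

Given a line $\mathcal L=\mathbb Re$ with $|e|=1$, write $k=xe+ye^\perp$ and $\mu=\lambda-y^2$. A site $n$ is *on* $\mathcal L$ if $\omega n=t_ne$ for some real $t_n$. In that case
$$
d_n=(x+t_n)^2-\mu .
$$

The line is *principal* if it contains a frequency of $V$. By (P), the frequencies on it are multiples of one vector $\omega n_*$ with $n_*$ primitive. They form a non-constant potential $v$ of one variable, with period $2\pi/q$, where $q=|\omega n_*|$.

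For $n$ on $\mathcal L$, the restriction of $T(k)$ to the coset $n+\mathbb Zn_*$ is $H_v(x+t_n)-\mu$. Here $H_v(x)$ is the Floquet fibre of $-d^2/dt^2+v$ with quasimomentum $x$. Let $\Delta_v$ be the Hill discriminant, and put
$$
f(x,\mu)=\Delta_v(\mu)-2\cos(2\pi x/q).
$$
Let $\Pi_R$ be the region where $|x|,|\sqrt\mu|\le R$ and where $|\operatorname{Im}x|,|\operatorname{Im}\sqrt\mu|$ are bounded by a fixed large constant. A polynomial is *normalized* if its largest coefficient has modulus $1$.

**Lemma 4.1.** *There is $C$ such that, for large $R$, the following hold in $\Pi_R$.*

*(i) $|(H_v(x)-\mu)^{-1}_{jj'}|\le R^C|f(x,\mu)|^{-1}e^{-|j-j'|}$.*

*(ii) Let $P(x,\mu)$ be normalized, of degree at most $2D$, and let $\epsilon\le1/R$. The set where $|f|\le\epsilon^C$ and $|P|\le\epsilon^C$ is covered by $R^C$ balls of radius $\epsilon$.*

The proof is in the Appendix. If $\gamma=\{P(x,y)=0\}$, we write $\widetilde P(x,\mu)$ for the product $P(x,y)P(x,-y)$, expressed in $(x,\mu)$ and normalized.

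### 4.2. The perturbed circle is not algebraic

Call $m\neq0$ principal if it lies on a principal line.

**Lemma 4.2.** *There is $A$ such that, for large $\rho$, no curve contains a path in $|\operatorname{Im}k|\le1$ with all of the following properties.*

*(i) The values of $k_1+ik_2$ on the path form a set of diameter at least $h$.*

*(ii) On the path $|d_0|\le h^{10}$. For $0<|m|\le N$ we have $|d_m|\ge h$, and $|d_m|\ge h^{-20}$ if $m$ is principal.*

*(iii) At each point of the path there is $u$ with $u(0)=\|u\|_\infty=1$ and $\|Tu\|_\infty\le\rho^{-A}$.*

*Proof.* Otherwise there are such paths, on curves $\{P=0\}$, along a sequence with $\rho\to\infty$ and $A\to\infty$. Scale $P$ so that $\max_{|k|\le10\rho}|P|=1$, and write $h=\rho^{-\alpha}$. Below, $J$ is a fixed integer and constants may depend on it.

*Step 1: rational approximations.* Define $k=k(z,w)$ by
$$
k_1+ik_2=\rho z,\qquad k_1-ik_2=\frac{\lambda+w}{\rho z},
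$$
so that $d_0=w$. Let $U_J$ be the set of $z$ with $1/2\le|z|\le2$ such that, at $w=0$ and for $0<|m|\le JQ$, we have $|d_m|\ge h^2$, and $|d_m|\ge h^{-19}$ if $m$ is principal. The projection of the path lies in $U_J$.

On $U_J$, if $V_{m-m'}\ne0$, then one of $|d_m|,|d_{m'}|$ is at least $h^{-19}$. Indeed, otherwise both $\omega m$ and $\omega m'$ are almost orthogonal to $k$. They are then parallel, hence principal, which is excluded. Therefore, for $z\in U_J$ and $|w|\le h^3$, the $j$-th term of
$$
\Sigma_J(z,w)=\sum_{j=1}^J(-1)^j\sum_{m_1,\dots,m_j\ne0}\frac{V_{-m_1}V_{m_1-m_2}\cdots V_{m_j}}{d_{m_1}\cdots d_{m_j}}
$$
is $O(h^{8j})$. By Cauchy's estimate, $w\mapsto-\Sigma_J(z,w)$ is a contraction of the disc $|w|\le h^4$ with constant $O(h^5)$.

Let $w_J(z)$ be the $J$-th iterate of $0$ under this map, and put
$$
F_J(z)=P\big(k(z,w_J(z))\big).
$$
This is a rational function whose degree is bounded in terms of $J$. We have $|F_J|\le1$ on $U_J$, and
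$$
F_{J'}-F_J=O(h^{5J})\quad\text{on }U_{J'},\qquad J'\ge J. \tag{4.1}
$$
On the path, solve the $m$-th equation in (iii) for $u(m)$, $m\ne0$, and substitute $J$ times into the equation at $0$. This gives $w+\Sigma_J=O(h^{8J}+\rho^{-A})$. Hence
$$
F_J=O(h^{5J})\quad\text{on the projection of the path.} \tag{4.2}
$$

*Step 2: continuation to the unit scale.* This step imitates the identity theorem of non-Archimedean analysis. Fix a point $a$ of the projected path, and let $\theta_0=1+2\alpha$. Passing to a subsequence, define for $0\le\theta\le\theta_0$
$$
\mathcal M_J(\theta)=\lim\frac1{\log\rho}\int_0^{2\pi}\log|F_J(a+\rho^{-\theta}e^{it})|\,\frac{dt}{2\pi}.
$$
The mean of $\log|z-z'|$ over $|z-a|=r$ is $\log\max(r,|z'-a|)$. So $\mathcal M_J$ is either Lipschitz or identically $-\infty$.

The holes in $U_J$ surround the two roots of each $d_m(k(z,0))$. By (ii), their radii are much smaller than their distances to $a$. Along a subsequence these distances are $\rho^{-\theta_m+o(1)}$.

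Any two of the roots are at a distance comparable to $1$ or to $1/\rho$. Hence, if $\theta_m<\theta_{m'}$, then $\theta_m\in\{0,1\}$. So the exponents $\theta_m$, for all $m$ together, take at most three values. These cut $[0,\theta_0]$ into intervals that do not depend on $J$.

Inside each interval the corresponding annuli lie in $U_J$, so $\mathcal M_J$ is convex and non-positive there. In these annuli the mean of $\log|F_J|$ over a circle differs from its maximum by $O(1)$, since the degree is bounded and there are no poles nearby. Thus (4.1) gives
$$
\max(\mathcal M_J,-5\alpha J)=\max(\mathcal M_{J'},-5\alpha J),\qquad J'\ge J,
$$
and by continuity this holds for all $\theta$. Therefore $\mathcal M=\lim_J\mathcal M_J$ is a continuous function with values in $[-\infty,0]$, convex on each of the closed intervals.

By (i), the projected path contains a point $z$ with $|z-a|\le\rho^{-\theta_0}$ whose distance from the zeros of $F_J$ is at least $c\rho^{-\theta_0}$. So (4.2) gives $\mathcal M_J(\theta_0)\le-5\alpha J$, that is, $\mathcal M(\theta_0)=-\infty$. Convexity and continuity, applied to one interval after another, yield $\mathcal M(0)=-\infty$.

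*Step 3: continuation to a principal direction.* The number $\mathcal M_J(0)$ does not change if $a$ is replaced by another bounded centre. Take as the centre the unit vector $a'$ orthogonal to a principal line $\mathcal L$. Each hole now lies within $Ch^{-19}/\rho$ of $a'$, or at a distance comparable to $1$.

The argument of Step 2 gives $\mathcal M=-\infty$ on $[0,1-20\alpha]$. So on the circle $|z-a'|=h^{-20}/\rho$, the function $F_J$ is smaller than any prescribed power of $1/\rho$ once $J$ is large.

Take an arc of this circle of length $1/(10\rho)$ with an endpoint on $|z|=1$. For $k=k(z,w_J(z))$ on the arc, $(x,\mu)\in\Pi_R$ with $R=h^{-21}$, and $x$ varies by at least a constant. For large $J$ we have $|\widetilde P(x,\mu)|\le\rho^{-1/2}$ there.

The terms of $\Sigma_J$ that visit a site off $\mathcal L$ are $O(1/\rho)$. The other terms involve only $\mathbb Zn_*$. Hence the Neumann sum of order $J$ on $\mathbb Zn_*$ is a vector $\psi$ with
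$$
\psi(0)=1,\qquad \|(H_v(x)-\mu)\psi\|=O(\rho^{-1}+h^{5J}).
$$
By Lemma 4.1(i), $|f(x,\mu)|\le\rho^{-1/2}$ on the arc. Lemma 4.1(ii), with $\epsilon=R^{-C-1}$, now covers its image by balls of total radius $1/R$. This is impossible, because $x$ varies by a constant. ∎

### 4.3. The initial scales

Let $N^{\beta^3}\le L\le N$ and $|\operatorname{Im}k_0|\le1/2$. If $\Lambda_L$ has no resonant site at $k_0$, there is nothing to prove at this point. Otherwise, translate the lattice so that the site $0$ is resonant. The box becomes a box $\Lambda\subset\Lambda_{2N}$, with least singular value $s(k)$.

Let $\nu$ be the direction of $\operatorname{Re}k_0$, and use the coordinates
$$
k=k_0+\xi\nu^\perp+\rho^{-1}\zeta\nu .
$$
Let $\mathbb B_r$ be the ball of radius $r\le1/N$ in $(\xi,\zeta)$. In it,
$$
\partial_\zeta d_n=2+o(1),\qquad \partial_\xi d_n=O(N),\qquad |n|\le3N. \tag{4.3}
$$
We prove two claims.

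**Claim 1.** *At $k_0$, all but $O(1)$ sites of $\Lambda$ are $(\log^2\rho,K)$-regular, for some $K\le\rho$.*

**Claim 2.** *Let $r=K^{-1}N^{-2b-2}$. There is a constant $A'$ such that, for every curve $\gamma$, the set $\gamma\cap\mathbb B_r\cap\{s<\rho^{-A'}\}$ is covered by balls of total radius $c_Dr$.*

Claim 1 and Lemma 2.1(b) give (B$_L$). Suppose that (A$_L$) fails for a path starting at $k_0$. Apply Lemma 3.2 in $\mathbb B_r$ with $\delta_0=K^{-1}N^{-b}$, $\delta_1=\rho^{-A'}$ and $\delta_2=e^{-\sqrt L}$. It gives $\sqrt L\le CL^\beta\log\rho$, which is false. So the two claims suffice.

If $|n|\le3N$ and $|d_n(k_0)|\le2\rho^{1/2}$, then $|\langle\nu,\omega n\rangle|\le C\rho^{-1/2}$. By (D), all such sites lie on one line. If one of them, with $n\neq0$, has $|d_n(k_0)|\le2h^{-20}$, call this line $\mathcal L$. Then the sites of $\Lambda_{3N}$ off $\mathcal L$ have $|d_n|\ge\rho^{1/2}$ in $\mathbb B_r$, and (2.1) gives $|x|\le h^{-21}$. Otherwise put $\mathcal L=\{0\}$. In both situations the sites of $\Lambda_{3N}$ off $\mathcal L$ have $|d_n|\ge h^{-20}$.

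*Case 1: $\mathcal L$ is not principal.* Every site coupled by $V$ to a site on $\mathcal L$ is off $\mathcal L$. Using (2.2) twice, we see that a site of $\Lambda$ on $\mathcal L$ with $|d_n|\ge h^{10}$ is $(2Q,1+2|d_n|^{-1})$-regular.

The second divided difference of $t\mapsto(x+t)^2-\mu$ equals $1$. So by (2.1), at most two sites of $\Lambda$ on $\mathcal L$ have $|d_n|<N^{-2\tau-1}$. This proves Claim 1 with $K=3N^{2\tau+1}$.

In the next argument the exponents $C_i$ do not depend on $\sigma$. The set in Claim 2 has at most $N^{C_1}$ components. If the claim fails, this set contains a path of diameter at least $N^{-C_2}$. At each point of the path some site on $\mathcal L$ has $|d_n|<h^{10}$, since otherwise Lemma 2.1(a) gives $s\ge\rho^{-2}$.

By (4.3), if $\xi$ stays in a disc of radius $\epsilon$, then $\zeta$ is confined to $|\Lambda|$ discs of radius $CN\epsilon+h^{10}$. Hence, for large $\sigma$, the coordinate $\xi$ varies by at least $N^{-C_3}$ on the path.

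If $\mathcal L$ is a line, then $x=\mathrm{const}\pm\xi+O(\rho^{-1/2})$ and
$$
d_n-d_m=(t_n-t_m)(2x+t_n+t_m).
$$
So we can pass to a sub-path on which $\xi$ varies by at least $N^{-C_4}$, and $|d_n-d_m|\ge N^{-C_4}$ for all distinct $n,m\in\Lambda_{3N}$ on $\mathcal L$. Now fix $\sigma\ge C_4+1$, large enough also for the preceding statements.

On the sub-path one fixed site has $|d_n|<h^{10}$, and the other sites on $\mathcal L$ have $|d_m|\ge h$. By Lemma 2.1(a), a vector realizing $s$ attains its maximum modulus at $n$. After translation by $n$, the sub-path has the properties listed in Lemma 4.2, with $A'-1$ in place of $A$. This is impossible for large $A'$.

*Case 2: $\mathcal L$ is principal.* Let $R=h^{-22}$. Let $n\in\Lambda$ lie on $\mathcal L$, and suppose $|f(x+t_n,\mu)|\ge\delta\ge\rho^{-1/4}$. We claim that $n$ is $(\log^2\rho,R^C/\delta)$-regular.

To see this, restrict $u$ to the coset of $n$, cut it off at distance $\frac12\log^2\rho$, and apply Lemma 4.1(i). The terms produced by the cut-off are negligible. The couplings to sites off $\mathcal L$ gain a factor $\rho^{-1/2}$ by (2.2). This proves the assertion.

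At most two cosets meeting $\Lambda$ have $|f|<\delta:=N^{-2\tau-1}$. Indeed, suppose there are three, and put $a_i=\pi(x+t_{n_i})/q$. By (2.1), $|\sin(a_i-a_j)|\ge cN^{-\tau}$. The numbers $\cos2a_i$ agree up to $\delta$, so $|\sin(a_i+a_j)|\le CN^\tau\delta$ for all three pairs. Subtracting the arguments for two pairs gives $|\sin(a_2-a_3)|\le CN^\tau\delta$, a contradiction. Each coset contains $O(1)$ resonant sites, so Claim 1 holds with $K=R^C$.

For Claim 2, apply Lemma 4.1(ii) to each coset and the corresponding translate of $\widetilde P$. Take for $\epsilon$ a sufficiently high power of $1/R$. The map $(\xi,\zeta)\mapsto(x,\mu)$ has a $CR$-Lipschitz inverse, so the exceptional balls have total radius at most $c_Dr$ in $(\xi,\zeta)$. At all other points of $\gamma\cap\mathbb B_r$, every coset has $|f|\ge\epsilon^C\ge\rho^{-1/4}$. There all sites are regular, and $s\ge\rho^{-2}$. This completes Step I.

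## 5. Induction

Take $D$ from Lemma 3.1 with $\varepsilon=1/10$, and let $\beta$ be small. Given $\kappa_0$, choose $\kappa\le\kappa_0$ in Step I. To prove Proposition 2.2 it suffices to derive (A$_L$) and (B$_L$), for $L>N$, from the same statements at the scales
$$
L_0=L^{\beta^3},\qquad L_1=L^\beta .
$$

Fix $k$ in the strip. By (A$_{L_0}$), Lemma 3.1 applies to $X=\{p\in\mathbb R^2:k+p\in Y_{L_0}\}$. So, if $\beta$ is small, at most $L_0^CL^{1/10}\le L^{1/5}$ sites $n\in\Lambda_L$ have $k+\omega n\in Y_{L_0}$. By (B$_{L_0}$) the other sites are $(L_0,e^{3\sqrt{L_0}})$-regular. Lemma 2.1(b) now gives (B$_L$).

Suppose (A$_L$) fails for a path on a curve $\gamma$, starting at $k_0$. We apply Lemma 3.2 to the matrix of $\Lambda_L$ in the ball of radius $e^{-L_0}$ about $k_0$, with
$$
M=L^{1/5},\qquad \delta_0=e^{-4\sqrt{L_0}},\qquad \delta_1=e^{-4\sqrt{L_1}},\qquad \delta_2=e^{-\sqrt L}.
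$$
Since $k_0\in Y_L$, we have $|k_0|\le\rho+CL$, and $\rho$ is at most a fixed power of $L$. So the first assumption follows from the count above and Lemma 2.1(a).

By (B$_{L_1}$) and Lemma 2.1(a), the set $\{s_L<\delta_1\}$ lies in the union of the sets $Y_{L_1}-\omega n$, $n\in\Lambda_L$. Each of them meets $\gamma$, inside the ball, in at most $L_1^C$ components. By (A$_{L_1}$) these have diameter at most $\exp(-L^{\beta^2})$, which is much less than $e^{-L_0}$. So the second assumption holds.

The lemma gives $\sqrt L\le CL^{1/5}L^{\beta/2}L^\beta$, which is false. Proposition 2.2 is proved. ∎

## 6. Isoenergetic Curves and Generalized Eigenfunctions

From now on $k$ is real. Let $N_0=\rho^{\kappa_0}$ and $N_{j+1}=N_j^{10/\beta}$. We take $\kappa_0$ so small that the powers of $N_3$ occurring below are less than $\rho^{1/100}$. Put $X_0=\{|d_0|\le v_0\}$, and for $j\ge1$
$$
X_j=Y_{N_j}\cap\mathbb R^2,\qquad r_j=e^{-N_{j-1}},\qquad \eta_j=e^{-N_j^\beta/10},\qquad K_j=e^{N_{j-1}^{2/3}}.
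$$
By Proposition 2.2, vertical segments in $X_j$, $j\geq1$, have length at most $\eta_j^{10}$. By the same proposition and Lemma 2.1(a),
$$
X_{j+1}\subset\bigcup_{|n|\le N_{j+1}}(X_j-\omega n),\qquad j\ge0. \tag{6.1}
$$

A $C^2$ graph $k_2=g(k_1)$ is *$j$-curved* if
$$
\tfrac12-2^{-j-2}\le-\rho g''\le4+2^{-j}
$$
at all its points. Take a cylindrical decomposition of $X_{j+1}$ adapted to all the translates in (6.1). Refine it so that, on each cell which is a graph, this double inequality holds everywhere or nowhere. There are at most $N_{j+1}^C$ cells. Let $Z_j$ be the finite set of limiting slopes at the ends of the $j$-curved cells.

### 6.1. Construction

Let $I_0=[-\rho/\sqrt2,\rho/\sqrt2]$ and $g_0(x)=\sqrt{\lambda-x^2}$. We construct sets $I_0\supset I_1\supset\cdots$. For $x\in I_j$ we also construct a function $g_j$ near $x$, and a neighbourhood $\mathcal U_j(x)$ of the point $k^{(j)}(x)=(x,g_j(x))$.

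*The first approximation.* Let $I_1$ consist of those $x\in I_0$ for which
$$
|d_n(k^{(0)}(x))|\ge2\rho^{1/2}\quad(0<|n|\le N_3),\qquad \operatorname{dist}(g_0'(x),Z_0)\ge\rho^{-3/4}.
$$
By (2.1), $|I_0\setminus I_1|\le\rho^{2/3}$. Let
$$
\mathcal U_1(x)=\{k:\ |k_1-x|\le\rho^{1/3},\ |d_0(k)|\le\rho^{1/3},\ k_2>0\}.
$$
On the twice larger complex bidisc in the variables $(k_1,d_0)$, we have $|d_n|\ge\rho^{1/2}$ for $0<|n|\le N_3$.

Let $u_1$ be supported in $\Lambda_{N_3}$, with $u_1(0)=1$ and $Tu_1=0$ on $\Lambda_{N_3}\setminus\{0\}$. The Neumann series gives
$$
|u_1(n)|\le(C\rho^{-1/2})^{\lceil|n|/Q\rceil},\qquad \Phi_1:=(Tu_1)(0)=d_0+O(\rho^{-1/2}).
$$
By Cauchy's estimates, $\partial_2\Phi_1\asymp\rho$ in $\mathcal U_1(x)$. The zero set of $\Phi_1$ there is the graph of a function $g_1$ with $\|g_1-g_0\|_{C^2}=O(\rho^{-3/2})$.

*The next approximations.* For $j\ge1$, let $I_{j+1}$ consist of those $x\in I_j$ for which
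$$
\operatorname{dist}(g_j'(x),Z_j)\ge\eta_j,\qquad k^{(j)}(x)+\omega n\notin X_j\quad(N_{j+2}<|n|\le N_{j+3}). \tag{6.2}
$$
Let $\mathcal U_{j+1}(x)\subset\mathcal U_j(x)$ be the closed disc of radius $3r_{j+1}$ about $k^{(j)}(x)$. In this disc the sites in (6.2) satisfy $s_{N_j}(k+\omega n)\ge e^{-2\sqrt{N_j}}$, so they are $(N_j,e^{3\sqrt{N_j}})$-regular.

Let $T'$ be $T$ with its row $0$ replaced by zeros. For $k\in\mathcal U_j(x)$, every site of $\Lambda_{N_{j+2}}\setminus\{0\}$ satisfies a regularity inequality that does not involve row $0$. As in Lemma 2.1(a),
$$
\|w\|\le K_j\|T'w\|\qquad\text{if }\operatorname{supp}w\subset\Lambda_{N_{j+2}}\setminus\{0\}. \tag{6.3}
$$
For $j\ge2$, let $u_j(k)$ minimize $\|T'u\|$ among the vectors supported in $\Lambda_{N_{j+2}}$ with $u(0)=1$. Then
$$
\|T'u_j\|\le e^{-N_{j+1}^2}. \tag{6.4}
$$
Indeed, the residual $\varrho=T'u_j$ vanishes at $0$. By the normal equations it satisfies $T\varrho=0$ on $\Lambda_{N_{j+2}}\setminus\{0\}$, and
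$$
\|\varrho\|^2=\langle\varrho,T\delta_0\rangle\le C\max_{|n|\le Q}|\varrho(n)|,
$$
where $\delta_0$ is the unit vector at the site $0$. Iterating the regularity inequalities $N_{j+2}/2N_{j-1}$ times bounds this maximum by $2^{1-N_{j+2}/2N_{j-1}}\|\varrho\|$, which proves (6.4). For $j=1$, (6.4) follows from the decay of $u_1$.

Put $\Phi_j=\langle Tu_j,u_j\rangle$, which agrees with the definition of $\Phi_1$. This is a real rational function of $k$ of degree at most $N_{j+2}^C$. By (6.3), its derivatives up to order three are bounded by $K_j^C$. On $\mathcal U_{j+1}(x)$, (6.3) and (6.4) give
$$
\|u_{j+1}-u_j\|+|\Phi_{j+1}-\Phi_j|\le e^{-N_{j+1}^2/2}. \tag{6.5}
$$
By interpolation, $\Phi_{j+1}-\Phi_j$ is at most $e^{-N_{j+1}^2/10}$ in $C^2$. So the equation $\Phi_{j+1}=0$ defines a function $g_{j+1}$ on $[x-r_{j+1},x+r_{j+1}]$ with
$$
\|g_{j+1}-g_j\|_{C^2}\le e^{-N_{j+1}}. \tag{6.6}
$$
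In particular, $\frac12\le-\rho g_j''\le4$ and $\partial_2\Phi_j\asymp\rho$ for all $j$.

We record one more consequence. Let $k\in\mathcal U_j(x)$, and let $\psi$ be a unit vector supported in $\Lambda_{N_{j+2}}$ with $\|T\psi\|\le\delta\le K_j^{-2}$. Applying (6.3) to $\psi-\psi(0)\delta_0$ gives $|\psi(0)|\ge c/K_j$. The identity $\langle T\psi,u_j\rangle=\langle\psi,Tu_j\rangle$ then gives
$$
|\Phi_j(k)|\le K_j^C\big(\delta+e^{-N_{j+1}^2}\big). \tag{6.7}
$$

### 6.2. The size of the removed sets

The second condition in (6.2) could remove a large set if another part of the resonant set were a translate of our curve. The next lemma excludes this, by following such a part back through the scales to the circle.

**Lemma 6.1.** *Let $j\ge1$ and $x\in I_j$. Let $\Gamma\subset X_j$ be a $j$-curved graph over an interval of length $\eta_j$, with slope $g_j'(x)$ at a point $p$. Then*
$$
|p-k^{(j)}(x)-\omega m|\le\rho^2\eta_j\qquad\text{for some }|m|\le2N_j .
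$$

*Proof.* We prove the statement for $j+1$, assuming it for $j$ when $j\ge1$. Write $\eta=\eta_{j+1}$ and $i=\max(j,1)$.

Over a sub-interval of length at least $\eta N_{j+1}^{-C}$, the upper ends of the vertical segments of $X_{j+1}$ through $\Gamma$ lie on a single cell $\Gamma'$. There $\Gamma'$ is within $\eta^{10}$ of $\Gamma$. By the mean value theorem, the second derivatives of the two graphs differ by at most $\eta$ at some point, and so do the first derivatives. Hence $\Gamma'$ is $j$-curved, and near $p$ its slope is $g'_{j+1}(x)+O(\eta)$. By (6.1), $\Gamma'+\omega n\subset X_j$ for some $|n|\le N_{j+1}$.

We first show that, for some $|m|\le2N_{j+1}$, the graph $\Gamma-\omega m$ lies in $\mathcal U_i(x)$, over the interval where $g_i$ is defined.

Let $j\ge1$. By (6.2) and (6.6), $\Gamma'$ has slope exactly $g_j'(x)$ at a point $p'$ with $|p'-p|\le C\rho\eta$, and it extends by at least $\eta_j$ on both sides of $p'$. The induction hypothesis puts $p'+\omega n$ within $\rho^2\eta_j$ of $k^{(j)}(x)+\omega m'$, where $|m'|\le2N_j$. Since $\rho^2\eta_j\ll r_j$, we may take $m=m'-n$.

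Let $j=0$. Then $\Gamma'$ has slope $g_0'(x)$ at a point $p'$ with $|p'-p|\le C\rho^{-1/2}$, and it extends by $\rho^{1/4}/5$ on both sides. Write this part of $\Gamma'+\omega n$ as the graph of $g(t)$. The function $F=t^2+g^2-\lambda$ is bounded, and
$$
F''=2(1+g'^2+gg'')
$$
is bounded too. Hence $F'=O(1)$, and $F''=O(\rho^{-1/2})$ at some point. Since $g''\asymp-1/\rho$, the latter forces $g\ge c\rho$. The former then gives $g'(t)=g_0'(t)+O(1/\rho)$. So the abscissa of $p'+\omega n$ is $x+O(1)$, and we may take $m=-n$.

Now every point of $\Gamma-\omega m$ admits a unit vector $\psi$, supported in $m+\Lambda_{N_{j+1}}\subset\Lambda_{N_{i+2}}$, with $\|T\psi\|\le e^{-\sqrt{N_{j+1}}}$. By (6.7), $\Gamma-\omega m$ is within $\eta^{10}$ of the graph of $g_i$. Comparing slopes, we find that the abscissa $x'$ of $p-\omega m$ satisfies $g_i'(x')=g_i'(x)+O(\eta)$. Since $|g_i''|\ge1/2\rho$, we get $|x'-x|\le C\rho\eta$. The statement for $j+1$ follows. ∎

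Cover $I_j$ by at most $C\rho/r_j$ intervals of length $r_j$ centred at its points. On each of them, the first condition in (6.2) removes a set of measure at most $C|Z_j|\rho\eta_j$.

For a fixed $n$ in (6.2), the set where $k^{(j)}(x)+\omega n\in X_j$ has at most $N_{j+3}^C$ components in such an interval. A component that meets $I_j$ is shorter than $\eta_j$. Otherwise Lemma 6.1 would give $|\omega(n-m)|\le\rho^2\eta_j$ with $m\ne n$, contrary to (2.1). Hence
$$
|I_j\setminus I_{j+1}|\le N_{j+3}^C\rho^2\eta_j/r_j\le r_j ,
$$
and $I_\infty=\bigcap I_j$ satisfies $|I_0\setminus I_\infty|\le2\rho^{2/3}$.

For $x\in I_\infty$, the points $k^{(j)}(x)$ converge to a point $k(x)$ that lies in every $\mathcal U_j(x)$. By (6.4)–(6.6), the vectors $u_j(k(x))$ converge to a vector $u$ with $T(k(x))u=0$ and $u(0)=1$. The bound for $u_1$, estimate (6.5) and the inclusion $\operatorname{supp}u_j\subset\Lambda_{N_{j+2}}$ give
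$$
|u(n)|\le\rho^{-1/3}|n|^{-b-3},\qquad n\ne0. \tag{6.8}
$$

## 7. Proof of Absolute Continuity and of Theorem 1.1

Let $H(k)=T(k)+\lambda$, which does not depend on $\lambda$, and fix a large $\rho_*$. Let $\mathcal G$ be the set of $k\in\mathbb R^2$ with $|k|\ge\rho_*$ for which $H(k)u=Eu$ has a solution with
$$
u(0)=1,\qquad |u(n)|\le2|k|^{-1/3}|n|^{-b-3}\quad(n\ne0).
$$
By compactness $\mathcal G$ is closed. The equation at the site $0$ gives $E=|k|^2+O(|k|^{-1/3})$.

For two such solutions we have $|\langle u,u'\rangle|\ge1/2$ and
$$
(E-E')\langle u,u'\rangle=\langle(H(k)-H(k'))u,u'\rangle .
$$
Hence
$$
E-E'=|k|^2-|k'|^2+O(|k-k'|). \tag{7.1}
$$
So $E=E(k)$ is well defined and continuous. On each ray it is a bi-Lipschitz function of $|k|^2$, with constants $1+O(1/|k|)$. In particular, a ray meets an isoenergetic set at most once.

By (6.8), for every large $\lambda$ the points $k(x)$, $x\in I_\infty$, belong to $\mathcal G$ and have energy $\lambda$. By (7.1), their polar angles satisfy
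$$
|x-x'|\le\rho|\cos\varphi-\cos\varphi'|+C|\varphi-\varphi'| .
$$
Therefore these angles fill $[\pi/4,3\pi/4]$ up to a set of measure $O(\rho^{-1/3})$. The hypotheses are invariant under rotations, so the same holds in the other three quarters. This proves statement 3. Statement 2 follows by integration in polar coordinates.

The last argument is a variant of the one in [KS3]. Let $u_k$ be the admissible solution of least norm; it depends measurably on $k$. For $F\in L^2(\mathcal G)$, extended by zero, define $SF\in L^2(\mathbb R^2)$ by
$$
\widehat{SF}(\xi)=\sum_nu_{\xi-\omega n}(n)\,F(\xi-\omega n).
$$
The terms with $n\ne0$ have total norm $O(\rho_*^{-1/3})\|F\|$, so $\|SF\|\asymp\|F\|$.

For $F$ with bounded support, $SF$ is in the domain of $H$ and $HSF=S(EF)$. Hence $S$ intertwines the resolvents of $H$ and of multiplication by $E$, and so also their spectral projections. For every Borel set $\mathcal A$,
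$$
\|\mathbf 1_{\mathcal A}(H)SF\|^2\asymp\int_{E(k)\in\mathcal A}|F(k)|^2\,dk .
$$
By the bi-Lipschitz property, the set $\{k\in\mathcal G:E(k)\in\mathcal A\}$ has measure comparable to $\int_{\mathcal A}|\mathcal B(\lambda)|\,d\lambda$. Thus the spectral measure of $SF$ is absolutely continuous. If $F>0$ on $\mathcal G$, it is equivalent to Lebesgue measure on $[\lambda_*,\infty)$, by statement 3. This proves statements 4 and 1. ∎

## 8. Appendix: Proof of Lemma 4.1

Rescale so that $q=1$, and write $\mu=p^2$.

*Part (i).* In $\Pi_R$, the solutions of Hill's equation with unit Cauchy data, and their derivatives, are $O(R)$ on a period. Variation of constants gives $\|(H_v(x)-\mu)^{-1}\|\le R^C/|f|$, and this bound holds for complex potentials too.

For real $a$, replacing $v(t)$ by $v(t+a)$ preserves $\Delta_v$ and multiplies the $(j,j')$ entry of the resolvent by $e^{ia(j-j')}$. By analyticity this remains true for $a=\pm i$, which proves (i).

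*The quasimomentum series is transcendental.* We use three classical facts about a smooth real periodic potential [M, MvM].

1. There is a formal series $\chi(p)=p+\sum_{j\ge1}a_jp^{-j}$ whose partial sums $\chi_J$ satisfy $\Delta_v(p^2)=2\cos2\pi\chi_J(p)+O(|p|^{-J})$ in horizontal strips.
2. Suppose the spectrum begins at $0$. Then the quasimomentum equals $p+\frac1\pi\int g(t)(t-p)^{-1}dt$ for $\operatorname{Im}p>0$. The function $g\ge0$ decays rapidly and is positive exactly when $t^2$ lies in a gap. Consequently $a_{j+1}=-\frac1\pi\int t^jg(t)\,dt$.
3. If exactly $n$ gaps are open, there are periodic functions $F_0=1,F_1,\dots,F_n$ and $F_{n+1}=0$ such that $4F_{j+1}'=4vF_j'+2v'F_j-F_j'''$.

Suppose $\chi$ is algebraic over $\mathbb C(p)$. Then it converges for large $|p|$, and this property survives the addition of a constant to $v$. By fact 2, $g$ has bounded support, so only finitely many gaps are open.

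Let $e^{ilt}$, $l\geq1$, be the highest harmonic of $v$. The recursion in fact 3 shows inductively that the highest harmonic of $F_j$ is $e^{ijlt}$, with a non-zero coefficient. This contradicts $F_{n+1}=0$. So $\chi$ is transcendental.

*Part (ii).* Cover the region in $(x,p)$ by $O(R^2)$ bidiscs of a small fixed radius, and consider one with centre $(x_0,p_0)$. Shifting $x$ by an integer, we may assume $|x_0|\le C$. Normalizing $P$ again costs a factor $R^C$.

Let $B$ be the disc about $p_0$ of four times that radius. There is a circle about $x_0$, of radius between $1/8$ and $1/4$, on which $|f|\ge c$ for all $p\in B$. It encloses at most two roots $x_i(p)$ of $f$, and $|f|\ge c\prod|x-x_i(p)|$ inside it. We may assume that it encloses at least one. The function
$$
G(p)=\prod_iP(x_i(p),p^2)
$$
is holomorphic in $B$. We claim that, on the smaller disc,
$$
|G(p)|\ge R^{-C}\prod_{j}|p-p_j| \tag{8.1}
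$$
for a bounded number of points $p_j\in B$.

This implies (ii). Indeed, if $|f|$ and $|P|$ are at most $\epsilon^{C'}$, then $x$ is close to a root, and $|G(p)|\le R^C\epsilon^{C'/2}$. So, for large $C'$, $p$ is within $\epsilon^4$ of some $p_j$, and $x$ is within $C\epsilon^2$ of a root $x_i(p_j)$.

For bounded $p_0$, (8.1) follows from compactness and Hurwitz's theorem, provided no $G$ vanishes identically. Suppose one does. Then $P$ vanishes on a branch $x(p)$ of the roots. Continue this branch to the ray $\operatorname{Im}p=1$, $\operatorname{Re}p\to+\infty$. By fact 1 it has there the expansion $j\pm\chi(p)$ with $j\in\mathbb Z$. This contradicts the transcendence of $\chi$.

Now let $|p_0|$ be large. By fact 1, the roots are $j_i\pm\chi_J(p)+O(|p_0|^{-J/2})$ with $|j_i|\le C|p_0|$. Hence
$$
G=G_J+O(|p_0|^{C-J/2}),\qquad G_J=\prod_iP\big(j_i\pm\chi_J(p),p^2\big).
$$
Each factor of $G_J$ is a constant of modulus at least $|p_0|^{-C}$ times $\Theta(p)=P_1(\chi_J(p),p^2)$, where $P_1$ is normalized.

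By transcendence and compactness, there is $n_0$, independent of $P_1$ and of large $J$, such that
$$
p^{n_0}\Theta(p)=P_2(p)+O(1/|p|).
$$
Here $P_2$ is a polynomial of degree at most $n_1=n_0+4D$ with a coefficient of modulus at least $c$. So one of the first $n_1+1$ Taylor coefficients of $p^{n_0}\Theta$, in the variable $(p-p_0)/|p_0|$, has modulus at least $c$. Cauchy's inequality gives $\max_B|\Theta|\ge c|p_0|^{-n_0-n_1}$.

The factors are Laurent polynomials whose degrees are bounded in terms of $J$. Therefore $\max_B|G_J|\ge c_J|p_0|^{-C}$, with $C$ independent of $J$. Fix $J$ large. As $|p_0|\to\infty$, every limit of $G/\max_B|G_J|$, in the variable $p-p_0$, is a non-zero polynomial of bounded degree. Hurwitz's theorem gives (8.1) again. ∎
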